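\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\title{The Randomized Criss-Cross Method Takes Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The least-index criss-cross method solves a linear program (LP) by looking only
at the signs of its dictionaries. This makes it a basic subroutine for
combinatorial redundancy detection and for oriented matroid programming. It is
exponential for a badly chosen order of the variables, and Fukuda conjectured
that a random order makes its expected running time polynomial.

We disprove this conjecture. We construct LPs with $M$ variables and entries of
$O(\log M)$ bits on which the expected number of pivots is $2^{\Omega(M)}$. As
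there are at most $2^M$ bases, this is optimal up to the constant in the
exponent. On a variant of the construction the method takes
$2^{\Omega(M/\log M)}$ pivots with probability $1-o(1)$.

The bound $2^{\Omega(M)}$ holds even for testing whether one inequality of a
polyhedral cone is redundant. On such an input the criss-cross method is the
simplex method with Bland's rule. Hence Bland's rule with a random order is
exponential in expectation as well.
\end{abstract}

\section{Introduction}

Deciding whether an inequality of a linear system is redundant amounts to
solving a linear program
\begin{equation}\label{eq:LP}
\begin{array}{ll}
\mbox{minimize} & x_f=c^Tx_N\\
\mbox{subject to} & x_B=b-Ax_N,\quad x_B\ge 0,\quad x_N\ge0,
\end{array}
\end{equation}
where $x_f\geq 0$ is the inequality in question. We write $E=B\cup N$ for the
set of variables and $M=|E|$ for their number.

Fukuda, G\"artner and Szedl\'ak \cite{FGS} showed that all redundancies can be
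found, in an output-sensitive way, from the \emph{signs} of the dictionary
entries alone. Their bounds are stated in terms of the time needed to solve
(\ref{eq:LP}) from signs, and they offer two algorithms for this task. One is
the least-index criss-cross method of Chang, Terlaky and Wang
\cite{Terlaky,FT97}. The other is the simplex method with Bland's rule
\cite{Bland}. Both depend on a linear order of the variables, and both are
exponential for a bad order \cite{AC,Roos,FK}.

The obvious remedy is to draw the order uniformly at random before the first
pivot. The resulting algorithms are the \emph{randomized criss-cross method} and
\emph{Random-Bland}. Fukuda conjectured that the former runs in expected
polynomial time; see \cite{Fukuda} and \cite[Section~4.3]{FGS}. This would give a
strongly polynomial algorithm for linear programming of the simplest possible
kind. The strongly polynomial algorithms announced in 2026 (see \cite{LTF} and
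the work of OpenAI cited there) compute with the magnitudes of the entries and do
not address the conjecture.

There was evidence in its favor. Fukuda and Namiki \cite{FN} proved that a random
order makes Murty's least-index method linear on Murty's exponential example.
Fukuda and Terlaky \cite{FT97,FT99} proved that short sequences of admissible
pivots exist. Moreover, the related Random-Facet rule of Kalai \cite{Kalai} and
of Matou\v{s}ek, Sharir and Welzl \cite{MSW} takes only
$2^{\tilde O(\sqrt M)}$ expected pivots. In the other direction, Matou\v{s}ek
\cite{Mat} gave a subexponential lower bound for Random-Facet on abstract
instances. The closest earlier result is due to Friedmann, Hansen and Zwick
\cite{FHZ}. They proved a lower bound of $2^{\tilde\Omega(\sqrt M)}$ for
Random-Bland and noted that no subexponential upper bound was known for it. Their
analysis follows a path of feasible bases, whereas the criss-cross method ignores
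the ratio test. We know of no earlier superpolynomial lower bound for the
randomized criss-cross method.

\paragraph*{Statement of Results.}
In Theorem~\ref{thm:exp} we show that the randomized criss-cross method can take
$2^{\Omega(M)}$ pivots in expectation. So the conjecture is false, and the method
is not even subexponential. The bound holds for full-dimensional LPs with a
feasible initial basis and an optimal solution. It also holds for LPs with $b=0$,
and therefore for Random-Bland.

In Theorem~\ref{thm:whp} we show that the failure is not confined to rare orders.
The criss-cross method can take $2^{\Omega(M/\log M)}$ pivots for almost every
order, and restarting it with new orders does not make it polynomial.

The proof rests on the recursive structure of the method: it solves the problem
on the early variables while the late ones are frozen. Our LPs consist of a
matrix game of size $4\times4$ or $3\times3$, together with a cycle of
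\emph{pools} of variables. A pool adds a multiple of a rank-one matrix to the
game. The multiple is the difference between two counts of frozen variables, so
it performs a random walk as we go through the order. Each time it reaches a
critical value, the solution of the game resets all unfrozen variables of the
next pool, and a recursive call begins. In that call the counts cancel, and the
situation is the same as before with the pools rotated. Since the walk is
recurrent, the calls branch at a constant rate per variable.

We borrow two ideas. Repeating a variable to influence its place in a random
order is used in \cite{FHZ}. Cyclic dependencies were used against a randomized
pivot rule by Morris \cite{Morris}, for linear complementarity problems.

\section{Basics}

We first recall the method. We then record two of its properties, which hold for
every LP.

\subsection{The Criss-Cross Method}

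The \emph{dictionary} of a basis $B$ with nonbasis $N$ expresses the basic
variables and the objective as
\[
x_i=d_{ig}+\sum_{j\in N}d_{ij}x_j,\qquad i\in B\cup\{f\}.
\]
We identify variables with their indices. To \emph{raise} a nonbasic variable
means to increase it while the other nonbasic variables stay at zero. Its column
lists the resulting rates of change.

A basic variable $e$ is \emph{infeasible} if $d_{eg}<0$, and its \emph{partners}
are the $j\in N$ with $d_{ej}>0$. A nonbasic variable $e$ is \emph{infeasible} if
$d_{fe}<0$, and its \emph{partners} are the $i\in B$ with $d_{ie}<0$.

Given a linear order on $E$, the criss-cross method repeatedly exchanges the
least infeasible variable with its least partner. If no variable is infeasible,
it stops with an optimal basis. If the least one has no partner, it stops with a
proof that the LP or its dual is infeasible. The method terminates for every LP
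and every order \cite{Terlaky,FT97}. It has no memory, so it never repeats a
basis.

If $b=0$, then $d_{ig}=0$ in every dictionary. No basic variable is ever
infeasible and every ratio test is a tie. In this case the method makes exactly
the pivots of the simplex method with Bland's rule.

\subsection{Frozen Variables}

Let $F$ be a final segment of the order and let $B$ be a basis. The
\emph{subproblem} $LP(F,B)$ arises by fixing the variables of $F\setminus B$ at
zero and dropping the sign constraints of the variables of $F\cap B$. We call the
variables of $F$ \emph{frozen}.

\begin{Lemma}\label{lem:frozen}
Suppose the method visits $B$. Let $B'$ be the first basis from then on at which
it stops or pivots on a variable of $F$. Then $B'\cap F=B\cap F$, and one of the
following holds at $B'$.
\begin{enumerate}
\item[(a)] No variable outside $F$ is infeasible. The basic solution is optimal
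for $LP(F,B)$.
\item[(b)] The least infeasible variable $e^*$ lies outside $F$ and has no
partner outside $F$. If $e^*$ is basic, then $LP(F,B)$ is infeasible. If it is
nonbasic, then raising it gives a direction that lowers the objective and
preserves feasibility in $LP(F,B)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If some variable outside $F$ is infeasible, then the least infeasible variable is
outside $F$. If it had a partner outside $F$, its least partner would be outside
$F$ too, contrary to the choice of $B'$. The statements about $LP(F,B)$ are read
off the dictionary of $B'$ after deleting the rows and columns of $F$.
\end{proof}

\subsection{Copies of Variables}

Suppose the variables are divided into \emph{primary} and \emph{auxiliary} ones.
The \emph{$k$-fold expansion} of the LP is defined on its initial dictionary.
Each row of a basic auxiliary variable is replaced by $k$ identical rows. Each
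column of a nonbasic auxiliary variable, including its cost, is replaced by $k$
identical columns. Given an order of the expansion, the \emph{leader} of a
variable is its least copy. A primary variable is its own leader.

\begin{Lemma}\label{lem:copies}
On the expansion, the method pivots only on leaders. It makes the same pivots as
on the original LP with the variables ordered like their leaders.
\end{Lemma}

\begin{proof}
The expanded system says that the copies of a row are equal, and it involves the
copies of a column only through their sum. Suppose only leaders have been pivoted
so far. Then the current dictionary, restricted to the leaders, is the current
dictionary of the original LP.

Consider a copy of a row that is not a leader. If its leader is basic, the two
rows are equal and the leader takes precedence. Otherwise the only nonzero entry
of its row is $+1$, in the column of the leader. Then it is neither infeasible
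nor a partner.

Now consider a copy of a column that is not a leader. If its leader is nonbasic,
the two columns are equal. Otherwise the only nonzero entry of its column is
$-1$, in the row of the leader, and again it is neither infeasible nor a partner.
So the next step involves only leaders and is the same in both LPs.
\end{proof}

\section{The Construction}

We define two LPs, the \emph{normalized program} and the \emph{conic program}.
They share most of their analysis. Both depend on an integer $m$, which we assume
to be sufficiently large. Put
\[
\delta=m^{-2},\qquad \eta=m^{-3},\qquad \eps=m^{-5}.
\]
All constants hidden in $O(\cdot)$ are absolute.

\subsection{Two Small Games}

The \emph{states} are the elements of $\Z_h=\{1,\dots,h\}$, where $h=4$ for the
normalized program and $h=3$ for the conic program. For each state $j$ define
$\alpha^j,\beta^j\in\R^{\Z_h}$ by
\[
\alpha^j_i=\begin{cases}1& i=j,\\ -\delta & i=j-1,\\ 6&\text{otherwise,}\end{cases}
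\qquad\qquad
\beta^j_i=\begin{cases}-\delta & i=j-1,\\ 1&\text{otherwise.}\end{cases}
\]
A \emph{pool} $a$ carries two vectors $u_a$ and $v_a$. The pool $j^+$ has
$(u_a,v_a)=(\alpha^j,\beta^j)$, and the pool $j^-$ has
$(u_a,v_a)=(\beta^j,\alpha^j)$. Both have \emph{index} $j$. We say that a pool
\emph{rests} in state $j$ if its index is $j+1$. In that case
$u_{aj}=v_{aj}=-\delta$, and otherwise $u_{aj},v_{aj}\in\{1,6\}$.

The normalized program uses the pools $1^+,2^-,3^+,4^-$, and the conic program
uses all six pools $j^\pm$. Their payoff matrices are, respectively,
\[
K=\begin{pmatrix}1&0&0&0\\-3&-1&3&0\\0&0&1&0\\3&0&-3&-1\end{pmatrix},
\qquad\qquad
K=\begin{pmatrix}0&1&-1\\-1&0&1\\1&-1&0\end{pmatrix}.
\]
Let $H^j$ be obtained from $K$ by adding $u_av_a^T$ for $a=j^+$ and subtracting
$u_av_a^T$ for $a=j^-$, as far as these pools are present, and then putting
$\delta=0$. Row $j$ and column $j$ of $H^j$ are as follows, with the entries
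listed in the order $j,j+1,\dots,j-1$.
\begin{center}
\begin{tabular}{l|c|c}
 & row $j$ & column $j$\\ \hline
normalized, $j$ odd & $(2,1,1,0)$ & $(2,3,6,3)$\\
normalized, $j$ even & $(-2,-3,-6,-3)$ & $(-2,-1,-1,0)$\\
conic & $(0,-4,-1)$ & $(0,4,1)$
\end{tabular}
\end{center}
Thus $(j,j)$ is a strict saddle point. With $V_j=H^j_{jj}$ we have
\begin{equation}\label{eq:saddle}
H^j_{ji}\le V_j-1\quad\text{and}\quad H^j_{ij}\ge V_j+1\qquad\text{for all }i\ne j.
\end{equation}

\subsection{The Linear Programs}

All variables are nonnegative. There are variables $p_i$ and $s_i$ for each state
$i$. Each pool $a$ has $m$ \emph{$z$-cells}, each with its own variables
$z,z',z''$. It also has $m$ \emph{$w$-cells}, each with its own variables
$w,w',w''$. Writing $|u_a|$ for the vector of absolute values, the cells of pool
$a$ satisfy
\begin{equation}\label{eq:cells}
z'=|u_a|\cdot p-z,\qquad z''=\eta\,|u_a|\cdot p+z,\qquad w=w'-w''-u_a\cdot p .
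\end{equation}
For each state $i$ define the linear form
\[
\pi_i=\sum_l K_{li}p_l+\sum_a\Bigl(|v_{ai}|\sum_{w\text{-cells of }a}(w'+\eta w'')
\;-\;v_{ai}\sum_{z\text{-cells of }a}z\Bigr).
\]
We impose the $h-1$ equations
\begin{equation}\label{eq:slack}
\pi_1+s_1=\dots=\pi_h+s_h
\end{equation}
and denote the common value by $\varphi$. The two programs are
\begin{center}
\begin{tabular}{lll}
normalized: & minimize $\varphi$ & subject to (\ref{eq:cells}), (\ref{eq:slack})
and $\sum_i p_i=1$,\\[2pt]
conic: & minimize $\varphi-\eps\sum_ip_i$ & subject to (\ref{eq:cells}) and
(\ref{eq:slack}).
\end{tabular}
\end{center}
Let $n_0$ be $h$ plus $3m$ times the number of pools. The normalized program has
$n_0$ equations and the conic program has $n_0-1$.

The variables $z$ and $w$ are primary, and all others are auxiliary. There are at
most $12m$ primary and at most $25m$ auxiliary variables. With respect to a
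basis, a variable $z$ is \emph{idle} if it is nonbasic, and a variable $w$ is
\emph{idle} if it is basic. A primary variable that is not idle is \emph{active}.

The initial basis contains $z',z''$ or $w$ from each cell of a pool of index $1$.
It contains $z,z''$ or $w'$ from each other cell, and all $s_i$ except one. In
the normalized program it also contains $p_4$. This is a basis, because the
nonbasic variables determine first $p$, then each cell, and then $s$. Its idle
variables are exactly the primary variables of the pools of index $1$.

In the conic program the omitted $s_i$ is arbitrary. In the normalized program
the basic solution has $p_4=1$ and is nonnegative on every cell. There we omit an
$s_i$ for which $\pi_i$ is largest, which makes the basis feasible.

We note three further properties, all of which pass to expansions.
\begin{enumerate}
\item The entries of the initial dictionaries are rational numbers with
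$O(\log m)$ bits.
\item Both feasible regions are full dimensional. Indeed, all variables are
positive if we take $p>0$, $z=|u_a|\cdot p/2$, $w''=1$, and then $w'$ and
$\varphi$ large enough.
\item The normalized program has an optimal solution. It is feasible, and
$\varphi$ is bounded below because $p$ and all $z$ are bounded.
\end{enumerate}

\subsection{Critical Subproblems}

Let $F$ be a set of primary variables and let $B$ be a basis. The \emph{excess}
$G_a$ of pool $a$ in $F$ is the number of its idle $z$ in $F$ minus the number of
its idle $w$ in $F$. The pair $(F,B)$ is \emph{$j$-critical} if $G_a=1$ for
$a=j^+$, $G_a=-1$ for $a=j^-$, and $G_a=0$ for all other pools.

Fix a $j$-critical pair. From here on, ``resting'' refers to the state $j$. A set
of variables is \emph{$j$-shaped} if it consists of $p_j$, all $s_i$ with
$i\ne j$, and the following variables from each cell. The columns distinguish the
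status of the primary variable of the cell.
\begin{center}
\begin{tabular}{l|c|c|c}
 & frozen, idle & frozen, active & not frozen\\ \hline
$z$-cell, not resting & $z',z''$ & $z,z''$ & $z,z''$\\
$w$-cell, not resting & $w$ & $w'$ & $w'$\\
$z$-cell, resting & $z',z''$ & $z,z'$ & $z',z''$\\
$w$-cell, resting & $w$ & $w''$ & either $w$ or $w''$
\end{tabular}
\end{center}
Every $j$-shaped set has $n_0$ elements. Let $X$ be the cone of all solutions of
(\ref{eq:cells}) and (\ref{eq:slack}) that satisfy the sign conditions of
$LP(F,B)$.

\begin{Lemma}\label{lem:shape}
Let $(F,B)$ be $j$-critical.
\begin{enumerate}
\item[(a)] Every $x\in X$ has $\varphi\ge (V_j-\eps)\sum_i p_i$.
\item[(b)] Some $x\in X$ has $\sum_i p_i=1$ and $\varphi<V_j+\eps$.
\item[(c)] Let $x\in X$ have $\sum_ip_i=1$ and $\varphi\le V_j+\eps$. Let
$\hat B$ be a set of $n_0$ variables that contains $B\cap F$ and the support of
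$x$. Then $\hat B$ is $j$-shaped.
\end{enumerate}
\end{Lemma}

\begin{proof}
To each cell we assign a \emph{loss} $\lambda$, a linear form that is nonnegative
on $X$. The last column below follows from (\ref{eq:cells}).
\begin{center}
\begin{tabular}{l|l|l}
cell & $\lambda$ & identity\\ \hline
$z$-cell, not resting, $z$ frozen idle & $-z$ & $z=-\lambda$\\
$z$-cell, not resting, otherwise & $z'$ & $z=|u_a|\cdot p-\lambda$\\
$z$-cell, resting & $z''$ & $z=\lambda-\eta|u_a|\cdot p$\\
$w$-cell, not resting, $w$ not frozen idle & $w+(1+\eta)w''$ &
$w'+\eta w''=u_a\cdot p+\lambda$\\
any other $w$-cell & $w'+\eta w''$ & $w'+\eta w''=\lambda$
\end{tabular}
\end{center}
Substituting these identities into $\pi_i$ gives
\begin{equation}\label{eq:pi}
\pi_i=\sum_l C_{li}p_l+\sum_{\text{cells}}\pm|v_{ai}|\,\lambda ,
\end{equation}
where $a$ is the pool of the cell, and
\[
C_{li}=K_{li}+\sum_{a\text{ not resting}}
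\bigl(n^w_a\,u_{al}|v_{ai}|-n^z_a\,|u_{al}|v_{ai}\bigr)
+\sum_{a\text{ resting}}m\eta\,|u_{al}|v_{ai}.
\]
Here $n_a^w$ and $n_a^z$ count the $w$ and the $z$ of pool $a$ that are not
frozen idle, so $n^w_a-n^z_a=G_a$. The only negative entries of $u_a$ and $v_a$
equal $-\delta$, and for $l=i=j$ none occurs in the first sum. Therefore
\begin{equation}\label{eq:C}
C_{li}=H^j_{li}+O(1/m),\qquad C_{jj}=V_j+O(m\eta\delta^2)=V_j+O(m^{-6}).
\end{equation}
For $i=j$ all signs in (\ref{eq:pi}) are $+$. Hence
\begin{equation}\label{eq:phi}
\varphi=\sum_lC_{lj}p_l+s_j+\sum_{\text{cells}}|v_{aj}|\,\lambda .
\end{equation}
Together with (\ref{eq:saddle}) and (\ref{eq:C}) this proves (a).

For (b), let $p$ be the $j$-th unit vector. In the pools that do not rest, set
all losses to zero. That is, take $z=0$ or $z=u_{aj}$, and take $w''=0$ with
$w'=0$ or $w'=u_{aj}$, the first choice applying to frozen idle variables. In the
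resting pools take $z=w=w'=0$ and $w''=\delta$, so that each loss is
$\eta\delta$. Put $s_i=\pi_j-\pi_i$. By (\ref{eq:saddle}), (\ref{eq:pi}) and
(\ref{eq:C}) these numbers are nonnegative, so the point lies in $X$. It has
$\varphi=V_j+O(m^{-6})<V_j+\eps$.

For (c), we obtain from (\ref{eq:saddle}), (\ref{eq:C}) and (\ref{eq:phi}) that
\[
\sum_{l\ne j}p_l=O(\eps),\qquad
\sum_{\text{cells}}\lambda=O(\eps/\delta)=O(m^{-3}).
\]
In particular $p_j>0$. Since $\eps=o(\delta)$, we have $|u_a|\cdot p\ge\delta/2$,
and $u_a\cdot p$ is negative for the resting pools and positive for the others.
By (\ref{eq:pi}), $\pi_i=H^j_{ji}+O(1/m)$. With (a) and (\ref{eq:saddle}) this
gives $s_i=\varphi-\pi_i>0$ for $i\neq j$. Now consider the cells.
\begin{itemize}
\item In a $z$-cell that does not rest, either $z$ is frozen idle and
$z',z''>0$, or $z=|u_a|\cdot p-\lambda>0$ and $z''>0$.
\item In a resting $z$-cell, $z'=(1+\eta)|u_a|\cdot p-\lambda>0$. Either $z$ is
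frozen active and so lies in $B\cap F$, or $z\ge0$ and $z''>0$.
\item A frozen idle $w$ lies in $B\cap F$.
\item In any other $w$-cell we have $w\ge 0$. If the cell does not rest, then
$w'=w+w''+u_a\cdot p>0$. If it rests, then $w+w''=w'-u_a\cdot p>0$, and $w=0$ in
case $w$ is frozen active.
\end{itemize}
So $\hat B$ contains a $j$-shaped set. Both sets have $n_0$ elements.
\end{proof}

\section{Chains}\label{sec:chains}

In this section the order is fixed. We show that the number of pivots is bounded
below by a quantity that depends only on the end of the order.

Let $e_1\succ e_2\succ\dots\succ e_L$ be the $L$ greatest variables, and assume
that they are all primary. Put $F_t=\{e_1,\dots,e_t\}$. The \emph{letter} of a
primary variable is its name, $z$ or $w$, together with its pool. The alphabet
has $8$ letters for the normalized program and $12$ for the conic program. The
letters of $e_1,\dots,e_L$ form the \emph{word} of the order.

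The \emph{trigger} of state $j$ consists of the $z$-letter of $j^+$ followed by
the $w$-letter of $j^-$, as far as these pools are present. So it has one letter
in the normalized program and two in the conic program. A \emph{$j$-block} is a
word that ends with the trigger of $j$ and, before the trigger, has equally many
$z$-letters and $w$-letters from each pool of index $j$. Letters of the other
pools are unrestricted.

A \emph{chain} is a sequence $0=t_0<t_1<\dots<t_q\le L$, with $q\geq0$, such that
the letters of $e_{t_{i-1}+1},\dots,e_{t_i}$ form an $i$-block for
$i=1,\dots,q$. States are always taken modulo $h$.

\begin{Theorem}\label{thm:chains}
On either program, the criss-cross method visits at least as many bases as the
word of the order has chains.
\end{Theorem}

Call a basis \emph{$(t,j)$-ready} if all excesses in $F_t$ are zero and, among
$e_{t+1},\dots,e_L$, exactly the variables from pools of index $j$ are idle. The
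theorem is a consequence of the next lemma.

\begin{Lemma}\label{lem:step}
Suppose the method visits a $(t,j)$-ready basis $B$, and the letters of
$e_{t+1},\dots,e_{t'}$ form a $j$-block. Then it later visits a
$(t',j+1)$-ready basis that differs from $B$, within $F_{t'}$, exactly in the
variables of the trigger.
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{thm:chains}]
The initial basis is $(0,1)$-ready. By Lemma~\ref{lem:step} and induction, for
every chain the method visits a basis with the following idle variables in $F_L$.
In the $i$-th block they are the variables from pools of index $i$, apart from
the trigger. After position $t_q$ they are the variables from pools of index
$q+1$.

This basis determines the chain. Once $t_{i-1}$ is known, the $i$-th trigger
begins at the first later position that holds an active variable from a pool of
index $i$. If there is no such position, then $q=i-1$. So distinct chains give
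distinct bases.
\end{proof}

We prove Lemma~\ref{lem:step} separately for the two programs. In both cases put
$F=F_{t'}$, and let $e=e_{t'}$ be the least frozen variable. The pair $(F,B)$ is
$j$-critical, and the variables of the trigger are frozen idle. Let $B'$ be the
basis given by Lemma~\ref{lem:frozen}.

We will use the following observation. If an infeasible variable has an auxiliary
partner, then its least partner lies outside $F_L$.

\subsection{The Normalized Program}

\begin{proof}[Proof of Lemma \ref{lem:step} for the normalized program]
By Lemma~\ref{lem:shape}(a,b), the subproblem $LP(F,B)$ is feasible and bounded,
with optimal value less than $V_j+\eps$. So case (a) of Lemma~\ref{lem:frozen}
holds, and $B'$ is $j$-shaped by Lemma~\ref{lem:shape}(c).

Suppose $B'$ contained $w''$ from a resting cell whose $w$ is not frozen. Then
$w''=\delta$ in the basic solution. Decreasing $w''$ and increasing $w$ by the
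same amount would decrease every $\pi_i$, contradicting optimality. Hence the
unfrozen primary variables that are idle at $B'$ are exactly those of the resting
pool, which has index $j+1$.

At $B'$, the vector $p$ stays equal to the $j$-th unit vector when a variable of
a cell is raised. If $j$ is odd, then $e$ is a nonbasic $z$ of pool $j^+$.
Raising it lowers $\varphi=\pi_j$ and lowers the basic variable $z'$ of its cell.
If $j$ is even, then $e$ is a basic $w$ of pool $j^-$. Its value is $-1$, and it
increases when the nonbasic variable $w'$ of its cell is raised.

In both cases $e$ is infeasible and has an auxiliary partner. No variable outside
$F$ is infeasible, so the method now exchanges $e$ with a variable outside $F_L$.
This makes $e$ active and all excesses in $F$ zero. The new basis is as claimed.
\end{proof}

\subsection{The Conic Program}

Here we follow the method from the pivot on the first variable of the trigger to
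the pivot on the second.

\begin{proof}[Proof of Lemma \ref{lem:step} for the conic program]
We have $V_j=0$. By Lemma~\ref{lem:shape}(b), $LP(F,B)$ has a feasible point with
negative objective value. All basic solutions are zero, so case (b) of
Lemma~\ref{lem:frozen} holds with a nonbasic variable $e^*$. Raising $e^*$ gives
a point $x\in X$ with $\varphi<\eps\sum_i p_i$. By Lemma~\ref{lem:shape}(a),
$p\neq0$, and we scale $x$ so that $\sum_ip_i=1$. By Lemma~\ref{lem:shape}(c),
the set $\hat B=B'\cup\{e^*\}$ is $j$-shaped.

The variable $e$ is a frozen idle $w$ of pool $j^-$. The variables $w',w''$ of
its cell and the $p_l$ with $l\ne j$ lie outside $\hat B$, so $x_e=-1$. Thus $e$
is a partner of $e^*$. It is the least one, as there is none outside $F$. The
next basis is therefore $\hat B\setminus\{e\}$.

\textbf{Claim:} Let $\hat B$ be any $j$-shaped set for which
$\hat B\setminus\{e\}$ is a basis. At this basis the infeasible variables are
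\begin{enumerate}
\item[(i)] the frozen idle $z$ of the pools that do not rest, and
\item[(ii)] the $w$ of the resting cells with $w''\in\hat B$.
\end{enumerate}

To prove the claim, we express the objective in the nonbasic variables, starting
from (\ref{eq:phi}). Each loss is already written in variables outside $\hat B$,
except in two kinds of resting cells. There (\ref{eq:cells}) gives
\[
\begin{array}{ll}
\lambda=z+\eta|u_a|\cdot p &\text{if } z\notin\hat B,\\[2pt]
\lambda=(1+\eta)w'-\eta w-\eta\,u_a\cdot p &\text{if } w''\in\hat B.
\end{array}
\]
These substitutions change the coefficient of $p_j$ by
$O(m\eta\delta^2)=O(m^{-6})$, and that of any other $p_l$ by $O(m\eta\delta)$. So
in the objective $\varphi-\eps\sum_ip_i$ the variable $p_j$ now has a coefficient
$-\theta$ with $0<\theta<2\eps$. Every other $p_l$ has a coefficient of at least
$1/2$. Among the remaining variables, exactly those in (i) and (ii) have negative
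coefficients.

The only basic variable left in this expression is $p_j$. The cell of $e$ gives
\begin{equation}\label{eq:pj}
p_j=w'-w''-w-\sum_{l\ne j}\beta^j_lp_l .
\end{equation}
After this substitution the variables $w',w'',w$ of that cell have the positive
coefficients $1-\theta$, $\eta+\theta$ and $\theta$. The coefficients of the
$p_l$ with $l\ne j$ remain positive. This proves the claim.

By (\ref{eq:pj}), raising a variable of type (i) or (ii) leaves $p=0$. It
therefore changes only its own cell and $s$.

As long as there is an unfrozen variable of type (ii), the method selects one.
Raising it lowers the $w''$ of its cell at rate $1$. For $i\ne j$ it increases
$s_i=\pi_j-\pi_i$ at rate $\eta(|v_{ai}|-\delta)>0$. So $w''$ is its only
partner. The pivot leads to another basis of the form in the claim, with one
variable of type (ii) fewer.

When no unfrozen variable of type (ii) remains, the unfrozen primary variables
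that are idle are exactly those of the resting pools, which have index $j+1$. No
variable outside $F$ is infeasible, and neither is $e$. Hence the least
infeasible variable is $e_{t'-1}$, the $z$ of the trigger. Raising it lowers the
basic variable $z'$ of its cell, so it is exchanged with a variable outside
$F_L$. Now both variables of the trigger are active, and all excesses in $F$ are
zero. The new basis is as claimed.
\end{proof}

\section{Lower Bounds for a Random Order}

We now draw the order uniformly at random.

\subsection{The Main Theorems}

In both theorems the LP has at most $M$ variables, entries of $O(\log M)$ bits, a
full-dimensional feasible region and a feasible initial basis.

\begin{Theorem}[\textbf{Expected Number of Pivots}]\label{thm:exp}
There is a constant $c>0$ such that for every sufficiently large $M$ the
following LPs exist.
\begin{enumerate}
\item[(a)] An LP with an optimal solution on which the randomized criss-cross
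method makes at least $2^{cM}$ pivots in expectation.
\item[(b)] An LP with $b=0$ on which the randomized criss-cross method and
Random-Bland make at least $2^{cM}$ pivots in expectation.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[\textbf{Almost All Orders}]\label{thm:whp}
There are a constant $c>0$ and a sequence $\xi_M\to0$ with the following
property. For every sufficiently large $M$ and every integer
$1\le r\le\sqrt M$, there is an LP with an optimal solution on which the
randomized criss-cross method makes at least $2^{cM/(r\log M)}$ pivots with
probability at least $1-\xi_M^{\,r}$.
\end{Theorem}

The choice $r=1$ gives the bound stated in the introduction. For
$r=\lceil\sqrt{M/\log M}\,\rceil$, a run finishes within $2^{\Omega(r)}$ pivots
with probability at most $2^{-r}$. So any scheme that restarts from the initial
basis with fresh random orders still needs $2^{\Omega(\sqrt{M/\log M})}$ pivots
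in expectation.

We derive both theorems from the next lemma. Order the primary variables
uniformly at random, and let $Z$ be the number of chains in the word of the $m$
greatest of them.

\begin{Lemma}\label{lem:count}
There is a constant $c_0>0$ such that the following hold for large $m$.
\begin{enumerate}
\item[(a)] For both programs, $\mathbb E[Z]\ge2^{c_0m}$.
\item[(b)] For the normalized program, $Z\ge 2^{c_0m}$ with probability
$1-o(1)$.
\end{enumerate}
\end{Lemma}

\begin{proof}[Proof of Theorems \ref{thm:exp} and \ref{thm:whp}]
Take the $k$-fold expansion of one of the two programs. It has at most $37km$
variables. Generate the order by giving the variables independent uniform labels
in $[0,1]$. Let $\mathcal E$ be the event that every auxiliary variable has a
copy with label below $1/2$, and at least $m$ primary variables have labels above
$1/2$. There are at least $8m$ primary variables, so
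\[
\Pr[\mathcal E]\ge(1-o(1))\,(1-2^{-k})^{25m}.
\]
The event $\mathcal E$ is independent of the relative order of the primary
variables, and hence of $Z$. If it occurs, the $m$ greatest leaders are primary.
By Lemma~\ref{lem:copies} and Theorem~\ref{thm:chains}, the method then makes at
least $Z-1$ pivots.

Choose a constant $k$ with $(1-2^{-k})^{25}\ge2^{-c_0/2}$, and put
$m=\lfloor M/(37k)\rfloor$. The expected number of pivots is at least
\[
\Pr[\mathcal E]\,(\mathbb E[Z]-1)\ge(1-o(1))\,2^{c_0m/2}.
\]
The normalized program gives Theorem~\ref{thm:exp}(a), and the conic program
gives Theorem~\ref{thm:exp}(b).

For Theorem~\ref{thm:whp}, use the normalized program with
$k=\lceil2\log_2M\rceil$ and $m=\lfloor M/(37kr)\rfloor$. Then $m\to\infty$
uniformly in $r$, and $\Pr[\mathcal E]=1-o(1)$. So the method makes at least
$2^{c_0m}-1$ pivots, except with a probability $\xi_M=o(1)$.

Now take $r$ such LPs on disjoint sets of variables and add their objectives.
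Every pivot takes place within one summand, and it is the pivot that the method
would make on that summand alone. Each summand has an optimal solution, so the
method stops only when all of them are solved. The $r$ induced orders are
independent, and the theorem follows.
\end{proof}

\subsection{Counting Chains}

It remains to prove Lemma~\ref{lem:count}. In both parts we first take the
letters independent and uniform. We then pass to the actual word, in which each
letter is drawn from a supply of $m$ without replacement.

\begin{proof}[Proof of Lemma \ref{lem:count}(a)]
Let $\mu_\ell$ be the probability that $\ell$ independent letters form a
$j$-block. It does not depend on $j$. For each pool of index $j$, consider the
number of its $z$-letters minus the number of its $w$-letters. These one or two
differences form a lazy simple random walk on $\Z$ or $\Z^2$, which is recurrent.
A block is a visit of this walk to the origin followed by the trigger, so
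$\sum_\ell\mu_\ell=\infty$.

Fix $\ell_0$ with $\sum_{\ell\le\ell_0}\mu_\ell\ge2$. Count only the chains with
$q$ blocks, each of length at most $\ell_0$. By independence, a word of length
$q\ell_0$ has at least $2^q$ such chains in expectation.

Fix $\gamma\in(0,1)$ with $(1-\gamma)^{\ell_0}\ge3/4$, and put
$q=\lfloor\gamma m/\ell_0\rfloor$. Let $\kappa$ be the size of the alphabet. In
each of the first $q\ell_0$ draws without replacement, every letter has
conditional probability at least $(1-\gamma)/\kappa$. So every word of length
$q\ell_0$ is at least $(3/4)^q$ times as likely as with independent letters.
Hence $\mathbb E[Z]\ge(3/2)^q$.
\end{proof}

A single block can be very long, so part (b) needs a further idea. We keep chains
waiting for all four pools at once, and use that one of four walks returns soon.

\begin{proof}[Proof of Lemma \ref{lem:count}(b)]
Consider an infinite sequence of independent letters. For $j\in\Z_4$, let
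$S_j(t)$ be the number of $z$-letters minus the number of $w$-letters from the
pool of index $j$ among the first $t$ letters. A chain $t_0<\dots<t_q$ is
\emph{open for $j$ at time $t$} if $q+1\equiv j$, $t_q\le t$ and
$S_j(t)=S_j(t_q)$. Let $O_j(t)$ be the number of these chains.

The \emph{$j$-pair} is the trigger of $j$ followed by the other letter of the
same pool. It leaves all four walks where they were, and its first letter extends
every chain that is open for $j$. So if the $j$-pair follows time $t$, then no
$O_i$ is smaller at time $t+2$ than at time $t$, and
\[
O_{j+1}(t+2)\ge O_{j+1}(t)+O_j(t).
\]
Let $\omega$ be the word of length $24$ made of the $1$-, $2$-, $3$- and
$4$-pair, repeated three times. For every $j$ it contains eight consecutive pairs
beginning with the $j$-pair. Hence, if $\omega$ follows time $t$,
\begin{equation}\label{eq:double}
\min_jO_j(t+24)\ge2\max_jO_j(t).
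\end{equation}

Let $T_1=t+24$ for the first time $t$ that is followed by $\omega$ and has
$S_1(t)=0$. At such a time the empty chain is open. By recurrence, $T_1$ is
almost surely finite. Let $T_{i+1}=t+24$ for the first time $t\ge T_i$ that is
followed by $\omega$ and has $S_j(t)=S_j(T_i)$ for at least one $j$. For this $j$
we have $O_j(t)\ge O_j(T_i)$. So (\ref{eq:double}) gives
$\min_jO_j(T_i)\ge2^i$.

The $T_i$ are stopping times, and the differences $T_{i+1}-T_i$ are independent
copies of one random variable $\tau$. To describe $\tau$, call a time $t\ge0$
\emph{good} if $S_j(t)=0$ for some $j$. Then $\tau-24$ is the first good time
followed by $\omega$.

\textbf{Claim:} $\mathbb E[\tau]<\infty$.

The first return time $R$ of a simple random walk on $\Z$ satisfies
$\Pr[R>\ell]=O(\ell^{-1/2})$, so $\mathbb E[\min(R,\ell)]=O(\sqrt\ell)$. Apply
Markov's inequality to a sum of $y$ such truncated return times. It shows that
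the walk returns fewer than $y$ times in $\ell$ steps with probability
$O(y/\sqrt\ell)$.

With probability $1-e^{-\Omega(t)}$, each pool supplies at least $t/5$ of the
first $t$ letters. Given the pools of the letters, the four walks are
independent. Put $\rho=\lceil t^{1/8}\rceil$. The probability of fewer than
$24\rho$ good times in $[0,t]$ is therefore at most
\[
O\bigl((\rho/\sqrt t\,)^4\bigr)+e^{-\Omega(t)}=O(t^{-3/2}).
\]
Now test the $24$ letters after time $0$ for equality with $\omega$. Start each
further test at the first good time that is not before the end of the previous
test. Each test succeeds with probability $8^{-24}$, whatever happened before it.
If there are $24\rho$ good times in $[0,t]$, then at least $\rho$ tests start in
$[0,t]$. Hence
\[
\Pr[\tau>t+24]\le O(t^{-3/2})+(1-8^{-24})^{\rho}.
\]
This is summable in $t$, which proves the claim.

By the law of large numbers, $T_i\le m$ holds for
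$i=\lfloor m/(2\,\mathbb E[\tau])\rfloor$ with probability $1-o(1)$. The first
$m$ letters then have at least $2^i$ chains.

Finally, the actual word is distributed as the first $m$ of $8m$ independent
letters, conditioned on each letter occurring exactly $m$ times. By Stirling's
formula this condition has probability $\Theta(m^{-7/2})$. Given any values of
the first $m$ letters, it has probability $O(m^{-7/2})$, the maximum of a
multinomial distribution with $7m$ trials. So the conditioning multiplies the
probability of failure by at most a constant.
\end{proof}

\subsection{Discussion}

The worst-case expected number of pivots of the randomized criss-cross method is
$2^{\Theta(M)}$, as it is for a fixed order. No other distribution of orders does
better if it is chosen without looking at the input, because we may relabel the
variables at random. The conic program is the redundancy test for one inequality
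of a full-dimensional cone. Thus a random order makes neither subroutine of
\cite{FGS} subexponential, even for a single test.

The results have limits. The expansions are degenerate, and
Theorem~\ref{thm:exp}(b) relies on degeneracy in an essential way. It says
nothing about Random-Bland on nondegenerate LPs, the setting of \cite{FHZ}. For
the conic program we bound only the expectation. For the normalized program we do
not know whether the factor $\log M$ in Theorem~\ref{thm:whp} can be removed. It
arises only from keeping all auxiliary variables out of the end of the order.

Our proof also uses that the order stays fixed during a run. Whether some other
method that reads only signs solves all oriented matroid programs in polynomial
time is not decided here.

\end{document}
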